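\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\asn}{asn}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Arithmetical rank of isolated singularities]
{Arithmetical rank of smooth projective varieties and isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

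\begin{abstract}
We show that the ideal of a smooth projective variety of codimension $c \geq 2$,
over any field, is generated up to radical by $3c-2$ polynomials, whatever its
dimension and degree. More generally, we bound the arithmetical rank of an
equidimensional affine variety in terms of its codimension and the dimension of
its singular locus.
\end{abstract}

\maketitle

\section{Introduction}
Let $R = K[x_1, \ldots, x_n]$, where $K$ is a field, and let $I$ be an ideal of
$R$. Elements $a_1, \ldots, a_r \in R$ are said to
\textit{generate $I$ up to radical} if
\begin{displaymath}
  \sqrt{(a_1, \ldots, a_r)} = \sqrt{I},
\end{displaymath}
and the least possible $r$ is the \textit{arithmetical rank} $\ara I$.
It is at least the height of $I$. In the other direction, Kronecker's bound
$\ara I \leq n+1$ was lowered to $n$ by Storch \cite{Storch} and by Eisenbud and
Evans \cite{EE}; see \cite{Ly88} for refinements. These upper bounds grow with
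the number of variables. It is natural to ask when the height alone controls
the arithmetical rank.

Kimura \cite{Kimura}, building on Barile and Terai \cite{BT}, showed that two
elements suffice for every Cohen--Macaulay squarefree monomial ideal of height
two. For arbitrary Cohen--Macaulay ideals of height two there is no bound at
all. By Bruns and Schw\"anzl \cite{BS}, the ideal of maximal minors of a generic
$m \times (m+1)$ matrix has arithmetical rank $m+1$. The varieties in this
example have large singular loci, and we show that this is unavoidable.

\begin{theorem}[See Theorem \ref{thm:main} and Corollary \ref{cor:lci}]
  \label{thm:intro}
  Let $I$ be an ideal of $R$ all of whose minimal primes have height $c \geq 2$.
  Assume that $I$ is locally a complete intersection outside a closed subset of
  dimension at most $s$, where $s \geq 0$. Then
  \begin{displaymath}
    \ara I \leq 3c-2 + s(2c-3).
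  \end{displaymath}
  In particular, the ideal of a smooth projective variety of codimension $c$
  satisfies
  \begin{displaymath}
    \ara I \leq 3c-2.
  \end{displaymath}
\end{theorem}

Thus four polynomials suffice for every smooth projective variety of
codimension two. As in \cite{Kimura}, the polynomials that we construct are in
general not homogeneous. They cut out the affine cone, and we do not claim that
homogeneous ones can be found. Nor do we know the best constant: for $s=0$ it
lies between $2c-1$ and $3c-2$ (Example \ref{ex:lower}).

Theorem \ref{thm:intro} should be compared with Hartshorne's conjecture
\cite{Ha74}, which says that a smooth variety of codimension $c$ in $\PP^N$,
over an algebraically closed field, is a complete intersection when $N > 3c$.
Since $N$ forms always suffice \cite{EE}, the conjecture predicts
$\ara I \leq 3c$ for all smooth projective varieties. Our theorem proves this
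prediction unconditionally. The conjecture is known when $N$ is large compared
with the degrees of the defining equations (see, e.g., Bertram, Ein and
Lazarsfeld \cite{BEL}). To our knowledge, no bound for $\ara I$ depending on $c$
alone was available, even for $c=2$.

The cohomological lower bounds for $\ara I$ have long been known to behave in
this way. For instance, the ideal of a smooth projective variety of codimension
$c$ satisfies $H_I^i(R) = 0$ for $i \geq 2c$. Results of this kind start with
Barth's theorem \cite{Barth} and are due to Ogus \cite{Ogus}, Faltings
\cite{Faltings}, Huneke and Lyubeznik \cite{HL} and, for \'etale cohomology,
Lyubeznik \cite{Ly93}. They show that certain obstructions vanish, but they
produce no equations. Good upper bounds have mostly come from explicit
constructions for special families, as in \cite{BT, BPW, BS, Kimura, KW}.

The paper is arranged as follows. Section 2 recalls some standard facts and
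states the problem behind our proof: does a bound for the arithmetical rank
descend along a finite surjective morphism (Problem \ref{prob:descent})?
In Section 3 we show that it does, in every Noetherian ring, at the cost of a
factor two (Theorem \ref{thm:descent}). Section 4 deduces Theorem
\ref{thm:intro}, in a more general form involving the analytic spread.
In Section 5 we apply this form to unions of subvarieties. It determines the
arithmetical rank of a general arrangement of linear subspaces of codimension
$c$ up to an error of $2c-2$.

\section{Preliminaries and the descent problem}
Here we fix the notation and formulate the problem to which the main theorem
will be reduced. All rings and schemes are Noetherian. A locally closed subset
carries its reduced structure unless equations for it are given.

Let $I$ be an ideal of a ring $R$. The arithmetical rank of $I$ is defined as in
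the introduction. We write $V(I)$ for the zero set of $I$ in $\Spec R$ and
$D(I)$ for its complement. Passing to powers, we may always take generators up
to radical inside $I$. Elements of $\sqrt{I}$ generate $I$ up to radical exactly
when they have no common zero on $D(I)$. In particular, for
$f_1, \ldots, f_t \in \sqrt{I}$ and $R' = R/(f_1, \ldots, f_t)$, we have
\begin{equation}
  \label{eq:quotient}
  \ara I \leq t + \ara IR'.
\end{equation}

For $\pp \in V(I)$, the \textit{analytic spread} $\ell(I_{\pp})$ is the Krull
dimension of $\bigoplus_{j \geq 0} I_{\pp}^j/\pp I_{\pp}^j$. Thus the fiber over
$\pp$ of the blow-up $\Proj R[It] \to \Spec R$ has dimension
$\ell(I_{\pp}) - 1$. If $I_{\pp}$ is generated by $e$ elements, then
$\ell(I_{\pp}) \leq e$.

We need two facts on affine schemes.

\begin{lemma}[{Chevalley; see \cite[Th\'eor\`eme 6.7.1]{EGA}}]
  \label{lem:Chevalley}
  Let $W \to T$ be a finite surjective morphism of Noetherian schemes.
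  If $W$ is affine, then so is $T$.
\end{lemma}

\begin{lemma}
  \label{lem:poles}
  Let $T$ be a closed subset of $D(I)$ and $A = \Gamma(T, \OO_T)$. Let
  $\overline{I}$ be the image of $I$ under the restriction map $R \to A$.
  If $a \in \overline{I}$ and $b \in A$, then $a^k b \in \overline{I}$ for all
  sufficiently large $k$.
\end{lemma}
\begin{proof}
  Let $\Spec R'$ be the closure of $T$ in $\Spec R$, so that $T = D(IR')$.
  The cokernel of $R' \to A$ is $H_I^1(R')$, and each of its elements is killed
  by a power of $I$. Hence $a^{k_0} b$ lies in the image of $R$ for some $k_0$,
  and $a^k b \in \overline{I}$ for $k > k_0$.
\end{proof}

Note that $\overline{I}$ is closed under sums, differences and products, but is
usually not an ideal of $A$.

\bigskip

If $\ara I \leq r$, then $D(I)$ is the union of $r$ affine open subsets, and so
is every scheme finite over $D(I)$. We ask for a converse.

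\begin{problem}
  \label{prob:descent}
  Let $\pi : W \to D(I)$ be a finite surjective morphism, where $W$ is the union
  of $r$ affine open subsets. Is $\ara I$ bounded in terms of $r$ alone?

  In particular, for a module-finite extension $R \subset R'$, is $\ara I$
  bounded in terms of $\ara IR'$?
\end{problem}

Taking norms gives bounds which grow with the degree of $\pi$. In our
application this degree grows with the degree of the variety, so we need a
bound which is independent of it.

\section{An answer to Problem \ref{prob:descent}}
Throughout this section, $I$ is an ideal of an arbitrary Noetherian ring $R$.

We begin with an affine closed subset of $D(I)$. In general, no single element
of $I$ is a unit on it; see \cite{Hellus, RV} and Example \ref{ex:two} below.
We show that two elements are enough. As in Kimura's proof of
\cite[Proposition 3.2]{Kimura}, we modify a pair of functions so as to absorb
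one generator of $I$ at a time. Here, however, one member of the pair is allowed
to have poles along $V(I)$ until the last step.

\begin{proposition}
  \label{prop:affine}
  Let $T$ be a closed subset of $D(I)$ which is an affine scheme. Then there are
  two elements of $I$ with no common zero on $T$.
\end{proposition}
\begin{proof}
  Let $A$ and $\overline{I}$ be as in Lemma \ref{lem:poles}. Let
  $a_1, \ldots, a_{\mu} \in \overline{I}$ be the images of generators of $I$,
  and put
  \begin{displaymath}
    J_j = (a_{j+1}, \ldots, a_{\mu})A, \qquad j = 0, 1, \ldots, \mu.
  \end{displaymath}
  Then $J_{\mu} = 0$. Also $J_0 = A$, since $T = \Spec A$ does not meet $V(I)$.
  We show by induction on $j$ that there are $q \in \overline{I}$ and $z \in A$
  such that
  \begin{equation}
    \label{eq:state}
    (q, z)A = A, \qquad z \in \overline{I} + qA + J_j.
  \end{equation}
  For $j=0$, take $q=0$ and $z=1$.

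  Suppose that $q, z$ satisfy (\ref{eq:state}) for some $j < \mu$, and put
  $p = a_{j+1}$. Subtracting a multiple of $q$ from $z$ does not change
  $(q,z)A$. So we may assume that
  \begin{displaymath}
    z \equiv y + pw \pmod{J_{j+1}}, \qquad y \in \overline{I}, \quad w \in A.
  \end{displaymath}
  We now choose three positive integers $m, M, N$, in this order, by Lemma
  \ref{lem:poles}. First choose $m$ with $z p^m \in \overline{I}$. Next choose
  $M \geq m$ such that
  \begin{displaymath}
    z (pw)^i y^{M-i} \in \overline{I}, \qquad i = 0, 1, \ldots, m-1.
  \end{displaymath}
  The binomial theorem gives
  \begin{equation}
    \label{eq:binomial}
    z (y+pw)^M = y' + z p^m b,
  \end{equation}
  where
  \begin{displaymath}
    y' = \sum_{i=0}^{m-1} \binom{M}{i} z (pw)^i y^{M-i} \in \overline{I},
    \qquad
    b = \sum_{i=m}^{M} \binom{M}{i} p^{i-m} w^i y^{M-i} \in A.
  \end{displaymath}
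  Finally choose $N$ with $q^N b \in \overline{I}$, and set
  \begin{displaymath}
    q' = z p^m + q^N, \qquad z' = z^{M+1}.
  \end{displaymath}
  Then $q' \in \overline{I}$. A prime ideal of $A$ containing $q'$ and $z'$
  would contain $z$ and $q$. Hence $(q', z')A = A$. By (\ref{eq:binomial}),
  \begin{displaymath}
    z' \equiv y' + z p^m b = (y' - q^N b) + q' b \pmod{J_{j+1}},
  \end{displaymath}
  and $y' - q^N b \in \overline{I}$. Thus $q', z'$ satisfy (\ref{eq:state}) for
  $j+1$.

  For $j = \mu$, we obtain $z = y + qw$ with $y \in \overline{I}$ and $w \in A$.
  Then $(q,y)A = (q,z)A = A$, so preimages of $q$ and $y$ in $I$ have no common
  zero on $T$.
\end{proof}

Now we answer Problem \ref{prob:descent}. An affine open subset of $W$ need not
have affine image in $D(I)$, but an affine \textit{closed} subset does, by Lemma
\ref{lem:Chevalley}. For this reason we start from the closed stratum of $W$
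and work upwards.

\begin{theorem}
  \label{thm:descent}
  Let $\pi : W \to D(I)$ be a finite surjective morphism. Suppose that there are
  closed subsets
  \begin{displaymath}
    \emptyset = W_0 \subset W_1 \subset \cdots \subset W_r = W
  \end{displaymath}
  such that each $W_j \setminus W_{j-1}$ is affine. Then
  \begin{displaymath}
    \ara I \leq 2r.
  \end{displaymath}
  In particular, this inequality holds if $W$ is the union of $r$ affine open
  subsets.
\end{theorem}
\begin{proof}
  By induction on $j$, we find $2j$ elements of $I$ whose common zero set $T_j$
  in $D(I)$ is disjoint from $\pi(W_j)$. For $j=0$ there is nothing to do.

  Suppose that $T_{j-1}$ has been found, and consider the closed subset
  \begin{displaymath}
    C = \pi^{-1}(T_{j-1}) \cap W_j
  \end{displaymath}
  of $W$. It does not meet $W_{j-1}$. Hence it is a closed subset of
  $W_j \setminus W_{j-1}$, and is affine. Its image
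  $\pi(C) = T_{j-1} \cap \pi(W_j)$ is closed in $D(I)$, and $C \to \pi(C)$ is
  finite and surjective. By Lemma \ref{lem:Chevalley}, $\pi(C)$ is affine.
  Proposition \ref{prop:affine} gives two elements of $I$ with no common zero on
  $\pi(C)$. Adding them to the previous $2j-2$ elements completes the induction.
  Since $\pi(W_r) = D(I)$, we get $T_r = \emptyset$, that is, $\ara I \leq 2r$.

  If $W = U_1 \cup \cdots \cup U_r$ with $U_i$ affine and open, take
  $W_j = W \setminus (U_{j+1} \cup \cdots \cup U_r)$. Then
  $W_j \setminus W_{j-1} = W_j \cap U_j$ is affine.
\end{proof}

\begin{corollary}
  \label{cor:finite}
  If $R \subset R'$ is a module-finite extension, then
  \begin{displaymath}
    \ara IR' \leq \ara I \leq 2 \ara IR'.
  \end{displaymath}
\end{corollary}
\begin{proof}
  The first inequality is clear. For the second, apply Theorem
  \ref{thm:descent} to $D(IR') \to D(I)$.
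\end{proof}

For $W$ of finite type over a field, chains as in Theorem \ref{thm:descent} are
the affine stratifications studied by Roth and Vakil \cite{RV}. The least
possible $r-1$ is their affine stratification number $\asn W$. Taking $\pi$ to
be the identity, we obtain
\begin{displaymath}
  \asn D(I) + 1 \leq \ara I \leq 2 (\asn D(I) + 1)
\end{displaymath}
for every non-nilpotent ideal of a finitely generated algebra over a field.

The factor $2$ in Corollary \ref{cor:finite} cannot be replaced by a smaller
constant.

\begin{example}
  \label{ex:two}
  Let $R = K[x,y,u,v]/(xy)$, $R' = R/(x) \times R/(y)$ and
  \begin{displaymath}
    I = (x, \, y - uv) \cap (y, \, x - uv^2).
  \end{displaymath}
  The single element $(y-uv, \, x-uv^2) \in R'$ generates $IR'$ up to radical.
  Suppose that $f \in R$ generates $I$ up to radical. Its images in
  $R/(x) = K[y,u,v]$ and $R/(y) = K[x,u,v]$ are then $\alpha (y-uv)^a$ and
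  $\beta (x-uv^2)^b$, with $\alpha, \beta \in K^{\times}$ and $a, b \geq 1$.
  Putting $x=y=0$, we get $\alpha (-uv)^a = \beta (-uv^2)^b$, which is
  impossible. Therefore $\ara IR' = 1$ and $\ara I = 2$.
\end{example}

\section{Proof of the main theorem}
From now on, $K$ is an arbitrary field, $R = K[x_1, \ldots, x_n]$ and
$X = \Spec R = \Aff^n$. The aim of this section is the following result.

\begin{theorem}
  \label{thm:main}
  Let $I$ be an ideal of $R$ all of whose minimal primes have height $c \geq 2$.
  Let $s \geq 0$ and $e \geq 1$ be integers. Suppose that there is a closed
  subset $S \subset V(I)$ of dimension at most $s$ such that
  $\ell(I_{\pp}) \leq e$ for all $\pp \in V(I) \setminus S$. Then
  \begin{displaymath}
    \ara I \leq e + 2c - 2 + s(2c-3).
  \end{displaymath}
\end{theorem}

The equations come in three groups. The first makes the remaining part of $D(I)$
affine over $X \setminus S$. The second provides a finite cover on which the
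points over $S$ can be discarded. The third is given by Theorem
\ref{thm:descent}.

The first group is found by a standard dimension count for hypersurfaces of
large degree; compare Gabber, Liu and Lorenzini \cite{GLL}.

\begin{lemma}
  \label{lem:generic}
  In the situation of Theorem \ref{thm:main}, put $X^{\circ} = X \setminus S$.
  There are $g_1, \ldots, g_{e-1} \in I$ such that the inclusion
  \begin{displaymath}
    D(I) \cap V(g_1, \ldots, g_{e-1}) \longrightarrow X^{\circ}
  \end{displaymath}
  is an affine morphism.
\end{lemma}
\begin{proof}
  Write $I = (a_0, \ldots, a_{\mu})$ and
  $\PP^{\mu} = \Proj K[t_0, \ldots, t_{\mu}]$. We first prove the following
  claim. Let $Q \subset X^{\circ} \times \PP^{\mu}$ be a closed subscheme whose
  fibers over $X^{\circ}$ have dimension at most $k$, where $k \geq 1$. Then
  there is a form $G \in K[t_0, \ldots, t_{\mu}]$ of positive degree such that
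  the fibers of $Q \cap V(G)$ have dimension at most $k-1$.

  Assume first that $K$ is algebraically closed. Let $L$ be the affine space of
  forms of degree $n$. By semicontinuity of the fiber dimension,
  \begin{displaymath}
    B = \{ (x, G) \in X^{\circ} \times L : \dim (Q_x \cap V(G)) \geq k \}
  \end{displaymath}
  is closed. For a closed point $x$, the fiber $B_x$ consists of the forms which
  vanish on some $k$-dimensional irreducible component $C$ of $Q_x$. Some ratio
  $t_i/t_j$ is a nonconstant rational function on $C$, so the $n+1$ monomials
  $t_i^{a} t_j^{n-a}$ are linearly independent on $C$. Hence $B_x$ has
  codimension at least $n+1$ in $L$, and $\dim B < \dim L$. Any $G$ outside the
  image of $B$ in $L$ has the required property.

  For general $K$, choose such a form $G$ over the algebraic closure. Its
  coefficients lie in a finite extension $K'$ of $K$. Since $Q$ is defined over
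  $K$, no conjugate of $G$ vanishes on a $k$-dimensional component of a
  geometric fiber. The norm of $G$ from $K'$ to $K$ is a product of such
  conjugates, so it has the same property. This proves the claim.

  Let $P \subset X^{\circ} \times \PP^{\mu}$ be the blow-up of $X^{\circ}$ along
  $I$, embedded by $a_0, \ldots, a_{\mu}$. Its fibers have dimension at most
  $e-1$. Applying the claim $e-1$ times, we find forms $G_1, \ldots, G_{e-1}$
  such that $Q = P \cap V(G_1, \ldots, G_{e-1})$ has finite fibers. Being
  projective over $X^{\circ}$, it is finite over $X^{\circ}$. Put
  $g_i = G_i(a_0, \ldots, a_{\mu}) \in I$. The blow-up is an isomorphism over
  $D(I)$, and it identifies $D(I) \cap V(g_1, \ldots, g_{e-1})$ with the
  complement in $Q$ of the zero set of $I\OO_Q$. This ideal is locally
  principal, so the inclusion of the complement in $Q$ is an affine morphism.
  Composing it with $Q \to X^{\circ}$ proves the lemma.
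\end{proof}

The second group consists of equations of cylinders and cones over $V(I)$, as in
classical elimination theory. We parametrize them by a finite cover of $X$ on
which a copy of $V(I)$ is cut out by $c$ equations. This is a form of the
reduction to the diagonal, a device also found in the cohomological theory
\cite{Faltings, HL}.

\begin{lemma}
  \label{lem:cover}
  Let $Z \subset X$ be a closed subset of pure codimension $c \geq 2$, and let
  $S \subset Z$ be a closed subset of dimension at most $s$. Then there exist
  $h_0, \ldots, h_s \in R$ vanishing on $Z$, a finite morphism $\pi : Y \to X$
  with image $V(h_0, \ldots, h_s)$, and an open subset $Y^{\circ} \subset Y$
  with the following properties:
  \begin{enumerate}
    \item[(i)] $\pi^{-1}(X \setminus Z) \subset Y^{\circ}$;
    \item[(ii)] $\pi(Y^{\circ}) \cap S = \emptyset$;
    \item[(iii)] $Y^{\circ}$ is the union of $(s+1)(c-2)+1$ affine open subsets.
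  \end{enumerate}
\end{lemma}
\begin{proof}
  (\textit{Step $1$})
  By Noether normalization, after an automorphism of $X$ we may write
  $X = \Aff^{n-c} \times \Aff^c$, where the first projection is finite on $Z$.
  Consider
  \begin{displaymath}
    \sigma : Z \times \Aff^c \longrightarrow X,
    \qquad \sigma(z, y) = z + (0, y).
  \end{displaymath}
  The map $(z,y) \mapsto (z, \sigma(z,y))$ is an isomorphism onto
  $Z \times_{\Aff^{n-c}} X$. Hence $\sigma$ is finite. We regard subschemes of
  $Z \times \Aff^c$ as schemes over $X$ by means of $\sigma$.

  For a nonzero form $\lambda \in K[y_1, \ldots, y_c]$ of positive degree, let
  $C_{\lambda} \subset \Aff^c$ be the cone which it defines, and set
  \begin{displaymath}
    Y_{\lambda} = Z \times C_{\lambda}, \qquad
    Y_{\lambda}^{\circ} = Z \times (C_{\lambda} \setminus \{ 0 \}).
  \end{displaymath}
  The scheme $Y_{\lambda}$ has pure dimension $n-1$ and contains
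  $Z \times \{ 0 \}$. Therefore $\sigma(Y_{\lambda})$ is a hypersurface
  containing $Z$. Since $R$ is factorial,
  $\sigma(Y_{\lambda}) = V(h_{\lambda})$ for some $h_{\lambda} \in R$.

  (\textit{Step $2$})
  Let $F$ be a scheme of finite type over $X$ with $\dim F \leq k$. We claim
  that $\lambda$ can be chosen so that
  \begin{equation}
    \label{eq:drop}
    \dim (F \times_X Y_{\lambda}^{\circ}) \leq k-1,
  \end{equation}
  where negative dimension means that the scheme is empty. Indeed,
  \begin{displaymath}
    F' = F \times_X \big( Z \times (\Aff^c \setminus \{ 0 \}) \big)
  \end{displaymath}
  is quasi-finite over $F$, so $\dim F' \leq k$. The coordinate $y$ defines a
  morphism $F' \to \PP^{c-1}$. By homogeneous prime avoidance, there is a form
  $\lambda$ of positive degree which does not vanish at the image of any generic
  point of $F'$. Its zero scheme in $F'$ is $F \times_X Y_{\lambda}^{\circ}$,
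  and (\ref{eq:drop}) follows.

  Starting with $F = S$ and using (\ref{eq:drop}) $s+1$ times, we obtain forms
  $\lambda_0, \ldots, \lambda_s$ such that
  \begin{equation}
    \label{eq:empty}
    S \times_X Y_{\lambda_0}^{\circ} \times_X \cdots
      \times_X Y_{\lambda_s}^{\circ} = \emptyset.
  \end{equation}

  (\textit{Step $3$})
  Put $h_i = h_{\lambda_i}$ and
  \begin{displaymath}
    Y = Y_{\lambda_0} \times_X \cdots \times_X Y_{\lambda_s}, \qquad
    Y^{\circ} = Y_{\lambda_0}^{\circ} \times_X \cdots
                \times_X Y_{\lambda_s}^{\circ}.
  \end{displaymath}
  The structure morphism $\pi : Y \to X$ is finite, and its image is
  $\bigcap_i \sigma(Y_{\lambda_i}) = V(h_0, \ldots, h_s)$. A point of
  $Y \setminus Y^{\circ}$ projects to $Z \times \{ 0 \}$ in some factor, so it
  lies over $Z$. This gives (i), and (ii) is (\ref{eq:empty}).

  Since $Y$ is affine, the morphism $Y \to \prod_i C_{\lambda_i}$ is affine. The
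  preimage of $\prod_i (C_{\lambda_i} \setminus \{ 0 \})$ is $Y^{\circ}$. Hence
  the composite
  \begin{displaymath}
    Y^{\circ} \longrightarrow \prod_{i=0}^{s} (C_{\lambda_i} \setminus \{ 0 \})
    \longrightarrow \prod_{i=0}^{s} \Proj K[y_1, \ldots, y_c]/(\lambda_i)
  \end{displaymath}
  is an affine morphism. Its target is projective over $K$, of dimension
  $(s+1)(c-2)$. A homogeneous system of parameters covers the target by
  $(s+1)(c-2)+1$ affine open subsets, and their preimages give (iii).
\end{proof}

We can now combine the three groups of equations.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Take $g_1, \ldots, g_{e-1}$ as in Lemma \ref{lem:generic}. Take
  $h_0, \ldots, h_s$, $Y$ and $Y^{\circ}$ as in Lemma \ref{lem:cover}, applied
  to $Z = V(I)$. All $g_i$ and $h_j$ lie in $\sqrt{I}$. Set
  \begin{displaymath}
    R' = R/(g_1, \ldots, g_{e-1}, h_0, \ldots, h_s), \qquad
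    T = D(IR'), \qquad W = Y \times_X T.
  \end{displaymath}
  Since $T$ lies in the image of $\pi$, the projection $W \to T$ is finite and
  surjective.

  The scheme $T$ is closed in $D(I) \cap V(g_1, \ldots, g_{e-1})$. So
  $T \to X^{\circ}$ is an affine morphism by Lemma \ref{lem:generic}. As $T$
  does not meet $Z$, property (i) of Lemma \ref{lem:cover} gives
  $W = Y^{\circ} \times_X T$. By property (ii), $Y^{\circ}$ maps into
  $X^{\circ}$. Thus
  \begin{displaymath}
    W = Y^{\circ} \times_{X^{\circ}} T,
  \end{displaymath}
  and $W \to Y^{\circ}$ is affine, being a base change of $T \to X^{\circ}$. By
  property (iii), $W$ is the union of $r = (s+1)(c-2)+1$ affine open subsets.

  Theorem \ref{thm:descent} now gives $\ara IR' \leq 2r$. By
  (\ref{eq:quotient}), we conclude that
  \begin{displaymath}
    \ara I \leq (e-1) + (s+1) + 2r = e + 2c - 2 + s(2c-3). \qedhere
  \end{displaymath}
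\end{proof}

\begin{corollary}
  \label{cor:lci}
  Let $I$ be an ideal of $R$ all of whose minimal primes have height $c \geq 2$.
  If $I$ is locally a complete intersection outside a closed subset of dimension
  at most $s$, where $s \geq 0$, then $\ara I \leq 3c-2+s(2c-3)$. In particular,
  $\ara I \leq 3c-2$ in each of the following cases:
  \begin{enumerate}
    \item[(i)] $\Spec R/I$ has only isolated singularities;
    \item[(ii)] $I$ is homogeneous, and $\Proj R/I$ is smooth or, more
      generally, a local complete intersection in $\PP^{n-1}$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Where $I_{\pp}$ is a complete intersection, it is generated by $c$ elements.
  So Theorem \ref{thm:main} applies with $e=c$. In case (i), take for $S$ the
  singular locus. In case (ii), take for $S$ the origin.
\end{proof}

Squarefree monomial ideals show that the order of growth in $c$ is correct.

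\begin{example}
  \label{ex:lower}
  Let $n = 2c$ and
  \begin{displaymath}
    I = (x_1, \ldots, x_c) \cap (x_{c+1}, \ldots, x_{2c}).
  \end{displaymath}
  This ideal defines two disjoint linear subspaces of $\PP^{2c-1}$. Lyubeznik
  \cite{Ly84} proved that for every squarefree monomial ideal $J$,
  \begin{equation}
    \label{eq:Lyubeznik}
    \pd R/J = \max \{ i : H_J^i(R) \neq 0 \} \leq \ara J.
  \end{equation}
  Here $\pd R/I = 2c-1$. So the bound $3c-2$ in Corollary \ref{cor:lci} cannot be
  lowered below $2c-1$.
\end{example}

\begin{example}
  \label{ex:height2}
  For $c=2$, the bound in Corollary \ref{cor:lci} is $s+4$. For instance, the
  ideal of every smooth threefold in $\PP^5$ is generated by four elements up to
  radical. The Segre threefold $\PP^1 \times \PP^2$ needs three \cite{BS},
  although its coordinate ring is Cohen--Macaulay. Hence the optimal bound for
  smooth projective varieties of codimension two is $3$ or $4$.
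\end{example}

\section{Application to unions of subvarieties}
Theorem \ref{thm:main} also applies to some varieties with a large singular
locus, because only the analytic spread has to be controlled. Put
$\mm = (x_1, \ldots, x_n)$.

\begin{theorem}
  \label{thm:union}
  Let $Z_1, \ldots, Z_m \subset \PP^{n-1}$ be local complete intersections of
  pure codimension $c \geq 2$. Suppose that no point lies on more than $k$ of
  them. Then the ideal $I$ of their union satisfies
  \begin{displaymath}
    \ara I \leq k(c-1) + 2c - 1.
  \end{displaymath}
\end{theorem}
\begin{proof}
  Let $J$ be the product of the homogeneous ideals of $Z_1, \ldots, Z_m$. It has
  the same radical as $I$. For $\pp \in V(J) \setminus \{ \mm \}$, the ideal
  $J_{\pp}$ is a product of at most $k$ ideals, each generated by $c$ elements.
  Hence $\bigoplus_j J_{\pp}^j/\pp J_{\pp}^j$ is a quotient of the Segre product
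  of at most $k$ polynomial rings in $c$ variables, and
  $\ell(J_{\pp}) \leq k(c-1)+1$. Now apply Theorem \ref{thm:main} to $J$ with
  $S = \{ \mm \}$, $s = 0$ and $e = k(c-1)+1$.
\end{proof}

We say that linear subspaces of codimension $c$ in $\Aff^n$, all passing through
the origin, are \textit{in general position} if the intersection of any $j$ of
them has codimension $\min \{ jc, n \}$. For such arrangements, Theorem
\ref{thm:union} is sharp up to an error which depends only on $c$.

\begin{corollary}
  \label{cor:arrangement}
  Let $2 \leq c < n$ and $k = \lfloor (n-1)/c \rfloor$. Let $I$ be the ideal of
  the union of $m \geq k$ linear subspaces of codimension $c$ in general
  position in $\Aff^n$. Then
  \begin{displaymath}
    k(c-1) + 1 \leq \ara I \leq k(c-1) + 2c - 1.
  \end{displaymath}
\end{corollary}
\begin{proof}
  Any $k+1$ of the subspaces meet only at the origin. So the upper bound follows
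  from Theorem \ref{thm:union}.

  Let $P_1, \ldots, P_k$ be the ideals of $k$ of the subspaces. In suitable
  coordinates, they are generated by pairwise disjoint sets of $c$ variables.
  Then $J = P_1 \cap \cdots \cap P_k = P_1 \cdots P_k$ is a squarefree monomial
  ideal. Its minimal free resolution is the tensor product of those of the
  $P_i$, so $\pd R/J = k(c-1)+1$. By (\ref{eq:Lyubeznik}), the module
  $H = H_J^{k(c-1)+1}(R)$ is nonzero.

  Put $\pp = P_1 + \cdots + P_k$. The module $H$ is extended from a graded
  module over the polynomial ring in the variables of $\pp$. Hence
  $H_{\pp} \neq 0$. Since $kc < n$, we have $\pp \neq \mm$, so $\pp$ lies on
  none of the other subspaces and $I_{\pp} = J_{\pp}$. Therefore
  $H_I^{k(c-1)+1}(R) \neq 0$, which gives the lower bound.
\end{proof}

\begin{example}
  Let $c=2$ and $n = 2d \geq 4$. For any arrangement of at least $d-1$ subspaces
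  of codimension two in general position in $\Aff^{2d}$, we obtain
  \begin{displaymath}
    d \leq \ara I \leq d+2,
  \end{displaymath}
  however many subspaces there are. For large $d$, this is about half of the
  bound of Eisenbud and Evans.
\end{example}

\end{document}
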